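\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ia}{\mathfrak a}
\newcommand{\ib}{\mathfrak b}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\ofl}{\omega_{\mathrm{fl}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\newtheorem{defi}{Definition}[subsection]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem*{quest}{Question}
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{subsection}

\begin{document}
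\title[K\"ahler degenerations and the SYZ conjecture]{Tropical limits of K\"ahler degenerations and the metric SYZ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the weak metric Strominger--Yau--Zaslow conjecture for maximal degenerations of Calabi--Yau manifolds with K\"ahler total space. The fibres need not be projective and the K\"ahler class need not be rational. This extends the theorem known for polarised families by work of Yang Li and Blum--Liu. We also obtain polynomial bounds for the Ricci-flat metrics outside a set of small measure, uniformly in the class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{The conjecture}

A compact K\"ahler manifold with trivial canonical bundle carries one Ricci-flat metric in each K\"ahler class \cite{Yau78}. Much of what is expected about the shape of these metrics comes from mirror symmetry. Strominger, Yau and Zaslow \cite{SYZ96} predicted that, near a large complex structure limit, the manifold is fibred by special Lagrangian tori. Kontsevich--Soibelman \cite{KS06} and Gross--Wilson \cite{GW00} added that the tori should shrink onto a real affine manifold carrying a solution of the real Monge--Amp\`ere equation.

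By a \emph{K\"ahler degeneration} of Calabi--Yau $n$-folds we mean the following data:
\begin{itemize}
\item a K\"ahler manifold $\cX$ of dimension $n+1$ and a proper holomorphic map $t\colon\cX\to\mathbb D$ with connected fibres $X_t$, which is a submersion away from $X_0$, and such that $X_0=\sum_{i\in I}E_i$ is a reduced simple normal crossing divisor;
\item a meromorphic $(n+1)$-form $\Omega$ with no zeros or poles outside $X_0$.
\end{itemize}
Writing $\Omega=\Omega_t\wedge\mathrm d\log t$ defines holomorphic volume forms $\Omega_t$ on the smooth fibres. After multiplying $\Omega$ by a power of $t$ we have $\operatorname{div}\Omega+X_0=\sum q_iE_i$ with $\min q_i=0$. A point is \emph{essential} if it lies on $n+1$ components with $q_i=0$, and the degeneration is \emph{maximal} if it has an essential point. By semistable reduction \cite{KKMS73}, every polarised maximal degeneration takes this form after a base change.

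We fix the convex hull $\cK$ of finitely many K\"ahler forms on $\cX$. For $\omega\in\cK$ and $t\neq0$ we put
\[
\lambda\doteq-\log|t|,\qquad \theta_t\doteq\lambda^{-1}\omega|_{X_t},\qquad \omega_t\doteq\theta_t+\ddc\varphi_t,
\]
where $\omega_t$ is Ricci-flat and $\min\varphi_t=0$. The probability measure proportional to $\omega_t^n$, and so to $|\Omega_t|^2$, is denoted by $\mu_t$.

\begin{quest}
How much of $(X_t,\omega_t,\Omega_t)$ is fibred by special Lagrangian tori when $t$ is small?
\end{quest}

The following answer was proposed by Yang Li \cite{Li22,Li23}, who stated it for polarised families.

\begin{conjecture}[Weak metric SYZ conjecture]
For a maximal degeneration there are open sets $W_t\subseteq X_t$, fibred by special Lagrangian tori, with $\mu_t(W_t)\to1$ as $t\to0$.
\end{conjecture}

\subsection*{The non-Archimedean approach}

Li proved the conjecture for the Fermat family \cite{Li22}. In \cite{Li23} he reduced the polarised case to a \emph{comparison property}: over the open faces of the essential skeleton, the non-Archimedean Calabi--Yau potential of \cite{BFJ15} should be constant on the fibres of the retraction to the dual complex. This was checked for further hypersurfaces, for instance in \cite{HJMM24}.

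Recently Li \cite{Li26} deduced the conjecture from the existence of valuatively independent bases for the section ring of the polarisation, and Blum--Liu \cite{BL26} constructed such bases. Together these works settle the polarised case.

This route needs sections of a line bundle. It does not apply to non-projective fibres, nor to an irrational class on a projective family. Apart from tori and hyperk\"ahler manifolds, where special tools exist (see \cite{GW00,OO21}), we know of no earlier result in those cases. We prove:

\begin{theorema}\label{thmA}
Let $(\cX,\Omega)$ be a maximal K\"ahler degeneration and let $\eps>0$. For all small $t\ne0$ and all $\omega\in\cK$, there is an open set $W_t\subseteq X_t$ with $\mu_t(W_t)\ge1-\eps$ that is fibred by special Lagrangian $n$-tori. The phase is constant on each connected component of $W_t$.
\end{theorema}

\subsection*{General strategy and main results}

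The work of Mesquita-Piccione \cite{MP24}, continued in \cite{MPWN25}, develops non-Archimedean pluripotential theory without sections. There the Berkovich space is replaced by the tropical spectrum of the semi-ring of coherent ideals, and the test functions come from vertical divisors on K\"ahler models. To turn a complex psh function into a tropical one, global generation is replaced by Demailly's regularization \cite[Theorem~5.1.4]{MP24}. That theory concerns models of $X\times\mathbb P^1$, so we cannot quote its theorems. We borrow its tropical spectrum to state Theorem~\ref{thmC}(iii). Our proof also involves a regularization, on the fibres of a degeneration, with constants independent of $t$.

Near an essential point $P$ choose coordinates with $t=z_0\cdots z_n$, and put
\[
\xi_j\doteq-\lambda^{-1}\log z_j\quad(1\le j\le n),\qquad x\doteq\operatorname{Re}\xi,\qquad \ofl\doteq i\sum \mathrm d\xi_j\wedge\mathrm d\bar\xi_j .
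\]
Let $\sigma_P$ be a copy of the open simplex $\{x_j>0,\ \sum x_j<1\}\subseteq\R^n$, and let $\Sk$ be the disjoint union of the $\sigma_P$. For $U\Subset\sigma_P$, the \emph{tube} $T(U)\subseteq X_t$ is the set of points of the chart with $x\in U$. The measures $\mu_t$ concentrate on tubes, and their images tend to a probability measure $\mu_0$ on $\Sk$ which is a positive multiple of Lebesgue measure on each face.

Our main estimate is the following. Put $N\doteq n(n^2+4n+5)+1$.

\begin{theorema}\label{thmB}
There are $C,\eps_0>0$ with the following property. Given $0<\eps\le\eps_0$, for all small $t\neq0$ and all $\omega\in\cK$ there is a compact set $R_{t,\eps}\subseteq\Sk$, at distance at least $\eps$ from the boundary, such that $\mu_0(R_{t,\eps})\ge1-C\eps$ and
\[
\eps^N\ofl\le\omega_t\le\eps^{-N}\ofl
\]
on the tube over the $\eps^N$-neighbourhood of $R_{t,\eps}$.
\end{theorema}

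As $t\to0$ the fibres accumulate on a tropical spectrum $\cX^\beth$ (Section~\ref{sec:trop}). Theorem~\ref{thmB} gives the predicted limit on the skeleton, and a form of the comparison property on $\cX^\beth$.

\begin{theorema}\label{thmC}
Fix $\omega$. Every sequence $t\to0$ has a subsequence for which there are a function $f$ on $\Sk$, convex on each face, and an open set $R\subseteq\Sk$ such that:
\begin{enumerate}[(i)]
\item the complement of $R$ has upper Minkowski dimension at most $n-1/N$;
\item $f$ is smooth on $R$, $\det D^2f$ is a positive constant on each $R\cap\sigma_P$, and $\varphi_t-f\circ x\to0$ in $C^\infty$, in the coordinates $\xi$, on tubes over compact subsets of $R$;
\item if $p_t\in X_t$ converges to a point of $\cX^\beth$ lying over $x\in R$, then $\varphi_t(p_t)\to f(x)$.
\end{enumerate}
\end{theorema}

The difficulty is that a psh function on a tube can have \emph{wells}: thin regions, such as neighbourhoods of divisors, where it falls far below its maximum on the torus fibres. We do not exclude the wells of $\varphi_t$ directly. We proceed as follows.
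\begin{enumerate}
\item We touch $\varphi_t$ from below, at most points, by a $(1-\eps)\theta_t$-psh function $\psi_t$.
\item We regularize $\psi_t$ on the whole of $X_t$. This uses part of the spare positivity, and fills the wells of $\psi_t$ near a typical point $x_0\in\Sk$.
\item We use the remaining positivity to add a cone with vertex $x_0$. This yields an $\omega_t$-psh function $u\ge0$ which is small at most points over $x_0$ and large \emph{everywhere} outside a tube. Wells of $\varphi_t$ only increase $u$.
\item Since $\omega_t$ is Ricci-flat, Harnack's inequality keeps $u$ small on a metric ball of definite radius. This ball therefore lies in the tube, and the gradient estimate for the harmonic functions $x_j$ bounds the metric on it.
\end{enumerate}

\subsection*{Comparison with the polarised case}

For one rational class, Theorem~\ref{thmA} is the theorem of \cite{Li26,BL26}, and we give an independent proof of it. The new cases are the irrational classes and the non-projective families. As far as we know, the uniformity in $\omega$, the rate in Theorem~\ref{thmB} and the dimension bound in Theorem~\ref{thmC} are new for polarised families as well.

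We do not prove that $f$ is independent of the subsequence; this would call for a non-Archimedean Calabi--Yau theorem on $\cX^\beth$. We also say nothing about singular fibres, or about the expected codimension two of the singular set.

\subsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:model} sets up the charts, the space $\cX^\beth$ and the test functions.
\item Section~\ref{sec:reg} proves the uniform regularization theorem.
\item Section~\ref{sec:ricci} collects the consequences of Ricci-flatness.
\item Section~\ref{sec:barrier} constructs the barrier and proves Theorem~\ref{thmB}.
\item Section~\ref{sec:syz} proves Theorems~\ref{thmC} and~\ref{thmA}.
\end{itemize}

\section*{Notations and Conventions}

We write $\ddc=i\partial\bar\partial$, and call $u$ $\theta$-psh if $\theta+\ddc u\ge0$. Balls in $\Sk$ are Euclidean, and balls in $X_t$ are taken for $\omega_t$. We let $\Sk_\eps$ be the set of points of $\Sk$ at distance at least $\eps$ from the boundary of their face.

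Constants $C,C_0,C_1,\dots$ never depend on $t$, $\omega\in\cK$ or $\eps$, and $C_n$ depends only on $n$. The parameter $\eps$ is fixed first. Then ``$t$ small'' may depend on $\eps$, and $o(1)$ tends to zero as $t\to0$, uniformly in $\omega$ and in the points under consideration.

\section{The tropical spectrum of a K\"ahler degeneration}\label{sec:model}

\subsection{Adapted charts and tubes}

An \emph{adapted chart} is a coordinate polydisc centred on $X_0$, relatively compact in a larger chart, on which $t=z_0\cdots z_k$ for some $0\le k\le n$. Small vectors $\zeta\in\C^n$ act on it, preserving $t$, by
\[
\zeta\cdot z\doteq\big(e^{-\zeta_1-\dots-\zeta_k}z_0,\ e^{\zeta_1}z_1,\dots,e^{\zeta_k}z_k,\ z_{k+1}+\zeta_{k+1},\dots,z_n+\zeta_n\big).
\]

We fix finitely many adapted charts $V_\alpha$ and open sets $V_\alpha''\Subset V_\alpha'\Subset V_\alpha$, such that the $V_\alpha''$ cover $X_0$. We arrange that each essential point $P$ is the centre of exactly one chart $V_P$, that $P\in V_P''$, and that the $V_P$ are disjoint. We write $\omega=\ddc\rho_\alpha$ on $V_\alpha$, with $\rho_\alpha$ bounded in every $C^k$ norm independently of $\omega\in\cK$.

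For $U\Subset\sigma_P$ and $t$ small, $T(U)$ lies in $V_P''$, and $\xi$ identifies it with $U+i(\R/2\pi\lambda^{-1}\Z)^n$. We regard functions on $T(U)$ as periodic functions on $U+i\R^n$. The action above becomes $\xi\mapsto\xi-\zeta/\lambda$. Let $\mathrm d\vartheta$ be the Haar probability measure of the torus factor.

The next lemma is a special case of the computations in \cite{KS06,BJ17}.

\begin{lemma}\label{lem:measure}
There are constants $m_P>0$ such that $\mu_0\doteq\sum m_P\,\mathrm dx|_{\sigma_P}$ is a probability measure and, on $T(\Sk_\eps\cap\sigma_P)$,
\[
\mu_t=(m_P+o(1))\,\mathrm dx\,\mathrm d\vartheta,\qquad \omega_t^n=(c_P+o(1))\,\ofl^n,
\]
with $C^{-1}\le c_P\le C$. In particular $\mu_t(T(\Sk_\eps))\ge1-C\eps$ for $t$ small.
\end{lemma}

\begin{proof}
On $V_\alpha$ there is a unit $F_\alpha$ such that
\[
\Omega_t=F_\alpha\, z_0^{q_0}\cdots z_k^{q_k}\,\mathrm d\log z_1\wedge\dots\wedge\mathrm d\log z_k\wedge\mathrm dz_{k+1}\wedge\dots\wedge\mathrm dz_n .
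\]
The numbers $-\log|z_0|,\dots,-\log|z_k|$ are bounded below and have sum $\lambda$. So the mass of $|\Omega_t|^2$ on $V_\alpha$ is $O(\lambda^{n-1})$, unless $k=n$ and all the exponents vanish, that is, unless $V_\alpha$ is some $V_P$.

In that case $F_P=F_P(P)+o(1)$ on $T(\Sk_\eps\cap\sigma_P)$, and the rest of $V_P$ has mass at most $C\eps\lambda^n$. This gives the first formula, with $m_P$ proportional to $|F_P(P)|^2$. The second follows because $\omega_t^n=\lambda^{-n}(\int_{X_t}\omega^n)\mu_t$, while $\ofl^n$ is a fixed multiple of $\lambda^{-n}\mathrm dx\,\mathrm d\vartheta$.
\end{proof}

\subsection{The tropical spectrum}\label{sec:trop}

The coherent ideals on $\cX$ that contain a power of $t$ form a semi-ring. Following \cite{MP24}, we consider its normalized tropical characters.

\begin{defi}
The space $\cX^\beth$ is the set of functions $v\ge0$ on this semi-ring such that
\[
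v(\ia\ib)=v(\ia)+v(\ib),\qquad v(\ia+\ib)=\min\{v(\ia),v(\ib)\},\qquad v(t)=1 .
\]
We say that $v$ \emph{lies over} $x\in\sigma_P$ if $v(\mathfrak m_P)>0$ and, for $1\le j\le n$, the value of $v$ on the ideal of the component $\{z_j=0\}$ of $X_0$ is $x_j$.
\end{defi}

For each $\ia$ choose a function $\|\ia\|$ on $\cX$ that is locally comparable to the sum of the moduli of a set of generators. As in the hybrid spaces of \cite{BJ17}, a net $p_t\in X_t$ with $t\to0$ \emph{converges} to $v$ if
\[
-\lambda^{-1}\log\|\ia\|(p_t)\longrightarrow v(\ia)\qquad\text{for every }\ia .
\]
The left-hand side is bounded, and it satisfies the identities of a character up to $O(1/\lambda)$. So every such net has a convergent subnet. If the limit lies over $x\in\sigma_P$, then $p_t\to P$ and $x(p_t)\to x$.

\subsection{Psh functions from the dual complex}

Let $s_i$ be the canonical section of $\mathcal O(E_i)$. Choose Hermitian metrics such that, near each essential point, $\|s_i\|$ equals the corresponding $|z_j|$ if $E_i$ passes through the point, and equals $1$ otherwise. Put
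\[
\Log_t\doteq(y_i)_{i\in I}\colon X_t\to\R^I,\qquad y_i\doteq-\lambda^{-1}\log\|s_i\| .
\]
This is the complex counterpart of the projection $v\mapsto(v(E_i))$ to the dual complex. The $y_i$ are uniformly bounded. On a tube over $\sigma_P$, the functions $x_1,\dots,x_n$ are among them.

\begin{lemma}\label{lem:pl}
\begin{enumerate}[(i)]
\item If $G\colon\R^I\to\R$ is convex and $L$-Lipschitz, then $G\circ\Log_t$ is $C_0L\theta_t$-psh.
\item There is a smooth form $\hat\omega_t\ge0$ cohomologous to $\theta_t$ such that $\hat\omega_t\ge C^{-1}\ofl$ on $T(\Sk_\eps)$ for $t$ small.
\end{enumerate}
\end{lemma}

\begin{proof}
The form $\lambda\,\ddc y_i$ is the restriction of a smooth form on $\cX$, so $-C\theta_t\le\ddc y_i\le C\theta_t$. This proves (i) for affine $G$, and a convex function is a supremum of affine ones.

It also gives $\ddc(y_i^2)\ge2i\partial y_i\wedge\bar\partial y_i-C\theta_t$. For (ii), take $\hat\omega_t=\theta_t+C^{-1}\ddc\sum y_i^2$ with $C$ large.
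\end{proof}

\section{Regularization along the fibres}\label{sec:reg}

\subsection{A uniform regularization theorem}

We use the Legendre transform of Kiselman \cite{Kis78} and glue local approximations as in \cite{Dem92,BK07}; compare also \cite{Dem94}. The point is that balls taken in logarithmic coordinates give constants independent of $t$.

\begin{lemma}\label{lem:balls}
There are $0<r_0<1\le A$ such that, for $r\le r_0$, the set $B_\alpha(z,r)\doteq\{\zeta\cdot z:|\zeta|\le r\}$ lies in $V_\alpha$ whenever $z\in V_\alpha'$, and
\[
B_\alpha(z,r/A)\subseteq B_\beta(z,r)\qquad\text{for all } z\in (V_\alpha'\cap V_\beta')\setminus X_0 .
\]
\end{lemma}

\begin{proof}
The vector fields generating the action on $V_\alpha$ form a frame of the bundle of logarithmic vector fields along $X_0$ that kill $t$. This bundle is defined on all of $\cX$. So the frames of $V_\alpha$ and $V_\beta$ are related by a holomorphic matrix, whose norm is at most some $A$ on a neighbourhood of $\overline{V_\alpha'}\cap\overline{V_\beta'}$.

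For $|\zeta|\le r_0$ the path $s\mapsto(s\zeta)\cdot z$, $0\le s\le1$, stays in that neighbourhood. Its velocity has norm at most $A|\zeta|$ in the frame of $V_\beta$. On $X_t$ this frame consists of the coordinate vector fields of $(\log z_1,\dots,\log z_k,z_{k+1},\dots,z_n)$, where $z$ now denotes the coordinates of $V_\beta$. Integrating, we find that the endpoint lies in $B_\beta(z,A|\zeta|)$.
\end{proof}

For $0<c\le r_0$ and a continuous function $v$ on $V_\alpha\cap X_t$, we define on $V_\alpha'\cap X_t$
\[
K_\alpha v(z)\doteq\inf_{0<r\le c}\Big(\sup_{B_\alpha(z,r)}v-\frac c\lambda\log r\Big).\]
This function is continuous, since the second term tends to $+\infty$ as $r\to0$.

If $v$ is psh, so is $K_\alpha v$. Indeed, the function
\[
(z,w)\mapsto\sup_{|\zeta|\le1}v\big((e^w\zeta)\cdot z\big)-\frac c\lambda\operatorname{Re}w
\]
is psh for $\operatorname{Re}w<\log c$ and independent of $\operatorname{Im}w$. By Kiselman's minimum principle \cite{Kis78}, the infimum over $w$ of such a function is psh.

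\begin{theorem}\label{thm:reg}
Let $0<c\le r_0$ and $0\le a\le1$, and let $t$ be small. For every continuous $a\theta_t$-psh function $\psi$ on $X_t$ there is a continuous $(a+C_1c)\theta_t$-psh function $\psi^c$ on $X_t$ such that
\[
|\psi^c-K_\alpha\psi|\le C_1c/\lambda\qquad\text{on }V_\alpha''\cap X_t,\text{ for every }\alpha .
\]
\end{theorem}

\begin{proof}
The function $\psi_\alpha\doteq K_\alpha(\psi+a\rho_\alpha/\lambda)-a\rho_\alpha/\lambda$ is $a\theta_t$-psh on $V_\alpha'\cap X_t$. Since $\rho_\alpha$ varies by at most $Cc$ on $B_\alpha(z,c)$, we have $|\psi_\alpha-K_\alpha\psi|\le Cc/\lambda$.

For $r\le c$, Lemma~\ref{lem:balls} gives, on $V_\alpha'\cap V_\beta'\cap X_t$,
\[
K_\alpha\psi(z)\le\sup_{B_\alpha(z,r/A)}\psi-\frac c\lambda\log\frac rA\le\sup_{B_\beta(z,r)}\psi-\frac c\lambda\log r+\frac c\lambda\log A .
\]
Hence $K_\alpha\psi\le K_\beta\psi+(c/\lambda)\log A$. By symmetry, $|\psi_\alpha-\psi_\beta|\le C_2c/\lambda$ on overlaps.

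Fix smooth functions $\chi_\alpha\colon\cX\to[-1,0]$ equal to $0$ on $V_\alpha''$ and to $-1$ outside a compact subset of $V_\alpha'$. Set
\[
\psi^c(z)\doteq\max_{\alpha:\ z\in V_\alpha'}\Big(\psi_\alpha(z)+2C_2\frac c\lambda\chi_\alpha(z)\Big).
\]
Near $\partial V_\alpha'$, the term of index $\alpha$ is smaller than that of any index $\beta$ with $z\in V_\beta''$. So $\psi^c$ is locally the maximum of a fixed finite family of continuous functions. As $\ddc\chi_\alpha\ge-C\omega$ on a neighbourhood of $X_0$, each of them is $(a+Cc)\theta_t$-psh. Finally $0\le\psi^c-\psi_\alpha\le C_2c/\lambda$ on $V_\alpha''\cap X_t$.
\end{proof}

\subsection{Filling the wells}

Let $B\Subset\sigma_P$ be a ball and $v$ a continuous psh function on $T(B)$. Its \emph{fibre maximum}
\[
\bar v(x)\doteq\max_{\operatorname{Re}\xi=x}v(\xi)
\]
is psh and independent of $\operatorname{Im}\xi$, hence convex. The next lemma says that the wells of $v$ are controlled by the variation of the slope of $\bar v$. Estimates of type (i) were introduced in this setting in \cite{Li22}. Put $D\doteq\pi\sqrt n+1$ and $\Lambda\doteq eD$.

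\begin{lemma}\label{lem:wells}
Suppose that $\bar v-\ell$ is $\tau$-Lipschitz on $B$, for an affine function $\ell$ and some $\tau>0$. Let $x\in B$ be at distance more than $\Lambda/\lambda$ from $\partial B$.
\begin{enumerate}[(i)]
\item The mean of $\bar v-v\ge0$ over $T(B(x,1/\lambda))$ is at most $C_n\tau/\lambda$.
\item If $\Lambda\tau\le c\le r_0$, then $|K_Pv(\xi)-\bar v(x)|\le(|\nabla\ell|+C_n)/\lambda$ for \emph{every} $\xi$ with $\operatorname{Re}\xi=x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\xi$ over $x$. Let $S(r)$ be the supremum of the psh function $v-\ell$ on the ball $|\xi'-\xi|\le r/\lambda$ in $\C^n$. For $r=D$ this ball covers $T(B(x,1/\lambda))$. Therefore
\begin{equation}\label{eq:S}
(\bar v-\ell)(x)\le S(D)\le S(\Lambda)\le(\bar v-\ell)(x)+\Lambda\tau/\lambda .
\end{equation}

After rescaling by $\lambda$, the function $\lambda(v-\ell-S(\Lambda))/\tau$ is psh and nonpositive on the ball of radius $\Lambda$. Its supremum on the ball of radius $D$ is at least $-\Lambda$. Such functions form a bounded set in $L^1$ of the smaller ball. Since $|\bar v-\ell-S(\Lambda)|\le2\Lambda\tau/\lambda$ on that ball, (i) follows.

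The function $S$ is convex in $\log r$, and $\log(\Lambda/D)=1$. So \eqref{eq:S} gives, for $r\le1$,
\[
S(r)\ge(\bar v-\ell)(x)-\frac{\Lambda\tau}\lambda\log\frac Dr .
\]
If $\Lambda\tau\le c$, we obtain for all $r\le c$
\[
\sup_{|\xi'-\xi|\le r/\lambda}v-\frac c\lambda\log r\ \ge\ \bar v(x)-\frac{|\nabla\ell|+c\log D}\lambda .
\]
This is the lower bound in (ii). For the upper bound take $r=c$, and use that $\bar v$ is $(|\nabla\ell|+\tau)$-Lipschitz.
\end{proof}

\section{The Ricci-flat potentials}\label{sec:ricci}

\subsection{Harnack's inequality}

Let $\Delta\doteq\tr_{\omega_t}\ddc$, a constant multiple of the Laplace--Beltrami operator. The heat semigroup $e^{s\Delta}$ preserves positivity and $\mu_t$-means. As $\omega_t$ has nonnegative Ricci curvature, the inequality of Li--Yau \cite{LY86} gives $H=H(n)\ge1$ such that, for every continuous $u\ge0$,
\begin{equation}\label{eq:LY}
e^{s\Delta/2}u(q)\le H\,e^{s\Delta}u(p)\qquad\text{whenever }d(p,q)^2\le s .
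\end{equation}

\begin{lemma}\label{lem:harnack}
Let $u\ge0$ be continuous and $\omega_t$-psh on $X_t$, let $s>0$, and let $0<\nu\le1$. For all $p$ outside a set of $\mu_t$-measure at most $\nu$,
\[
\sup_{B(p,\sqrt s)}u\le H\big(u(p)+2ns/\nu\big).
\]
\end{lemma}

\begin{proof}
We have $\Delta u\ge-n$, so $u\le e^{s'\Delta}u+ns'$ for every $s'>0$. Thus $e^{s\Delta}u+ns-u$ is nonnegative, and its mean is $ns$. It is therefore at most $ns/\nu$ outside a set of measure at most $\nu$. If $p$ lies outside this set and $d(p,q)^2\le s$, then \eqref{eq:LY} gives
\[
u(q)\le e^{s\Delta/2}u(q)+ns/2\le H\big(u(p)+ns/\nu\big)+ns/2 .\qedhere
\]
\end{proof}

\subsection{The diameter and the convex potentials}

The following diameter bound is due to Li--Tosatti \cite{LT24} for polarised families. Their argument uses an averaging trick from \cite{DPS93} and needs no sections. We include it.

\begin{prop}\label{prop:diam}
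For $t$ small, $\diam(X_t,\omega_t)\le C$ and $\int\varphi_t\,\mathrm d\mu_t\le C$.
\end{prop}

\begin{proof}
Fix a ball $B\Subset\sigma_P$. We have $\int\omega_t\wedge\hat\omega_t^{n-1}=\int\omega_t^n$, so Lemmas~\ref{lem:measure} and~\ref{lem:pl} give
\[
\int_{T(B)}\tr_{\ofl}\omega_t\,\mathrm d\mu_t\le C .
\]
Let $Q\doteq B+i[0,2\pi/\lambda]^n$, a convex fundamental domain. Joining $p,q\in Q$ by a segment, we get
\[
d(p,q)\le C\int_0^1(\tr_{\ofl}\omega_t)^{1/2}\big((1-s)p+sq\big)\,\mathrm ds .
\]
If $p$ and $q$ are independent and uniform in $Q$, then $(1-s)p+sq$ has density at most $2^{2n}$ with respect to the uniform law. So the mean of $d(p,q)$ is bounded. It follows that some ball $B(p_0,C_3)$ has measure at least $C_3^{-1}$.

Let $q$ be a point at distance $d>C_3$ from $p_0$. This ball lies in $B(q,d+C_3)\setminus B(q,d-C_3)$, so the Bishop--Gromov inequality gives
\[
C_3^{-1}\le1-\Big(\frac{d-C_3}{d+C_3}\Big)^{2n}\le\frac{4nC_3}d .
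\]
This bounds the diameter.

Next, $\Delta\varphi_t\le n$, so $e^{s\Delta}\varphi_t\le\varphi_t+ns$. Apply \eqref{eq:LY} with $\sqrt s=\diam X_t$ and with $p$ a zero of $\varphi_t$. We get $e^{s\Delta/2}\varphi_t\le Hns$ everywhere, and it remains to integrate.
\end{proof}

On tubes over $\sigma_P$, the function $\tilde\varphi_t\doteq\varphi_t+\rho_P/\lambda$ is a potential of $\omega_t$. Let $f_t$ be its fibre maximum.

\begin{lemma}\label{lem:convex}
For $t$ small, $|f_t|\le C\eps^{-n}$ on $\Sk_{\eps/2}$, and $f_t$ is $L$-Lipschitz on each face of $\Sk_{\eps/2}$, with $L\doteq C\eps^{-n-1}$. Moreover,
\[
\int_{T(\Sk_\eps)}(f_t-\tilde\varphi_t)\,\mathrm d\mu_t\le CL/\lambda .
\]
\end{lemma}

\begin{proof}
We have $\tilde\varphi_t+C\ge0$. If $\operatorname{Re}\xi=x\in\Sk_{\eps/4}$, then the value of $\tilde\varphi_t+C$ at $\xi$ is at most its mean on the ball of radius $\eps/8$ about $\xi$. The periods $2\pi/\lambda$ are much smaller than $\eps$, so this mean is at most $C_n$ times the mean over $T(B(x,\eps/8))$. By Proposition~\ref{prop:diam} and Lemma~\ref{lem:measure}, the latter is at most $C\eps^{-n}$.

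So $|f_t|\le C\eps^{-n}$ on $\Sk_{\eps/4}$, and convexity gives the Lipschitz bound. For the last assertion, apply Lemma~\ref{lem:wells}(i) with $\ell=0$ and $\tau=L$, and integrate in $x$.
\end{proof}

\section{From complex to tropical geometry}\label{sec:barrier}

Throughout this section $\eps\le\eps_0$, with $\eps_0$ sufficiently small. We fix
\[
\gamma\doteq\min\Big\{r_0,\frac1{C_0+C_1}\Big\},\qquad \kappa\doteq\min\Big\{\frac1{6\Lambda},\frac1{16H}\Big\},
\]
which do not depend on $\eps$, and we put
\[
c\doteq\gamma\eps,\qquad\tau\doteq\kappa c,\qquad\delta\doteq\eps^{n+3}.
\]

\subsection{A minorant with spare positivity}

We use an equation that Berman \cite{Ber19} employed to approximate psh envelopes. By the theorem of Aubin and Yau \cite{Aub78,Yau78}, there is a smooth $\psi_t$ on $X_t$ such that $(1-\eps)\theta_t+\ddc\psi_t>0$ and
\[
\big((1-\eps)\theta_t+\ddc\psi_t\big)^n=e^{\lambda(\psi_t-\varphi_t)}\,\omega_t^n .
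\]

\begin{lemma}\label{lem:minorant}
We have $\psi_t\le\varphi_t$, and $\mu_t\{\psi_t<\varphi_t-1/\lambda\}\le2n\eps$.
\end{lemma}

\begin{proof}
At a maximum of $\psi_t-\varphi_t$ we have $0<(1-\eps)\theta_t+\ddc\psi_t\le\omega_t$. The equation then gives $\psi_t\le\varphi_t$ there, and hence everywhere. Integrating the equation,
\[
\int\big(1-e^{\lambda(\psi_t-\varphi_t)}\big)\,\mathrm d\mu_t=1-(1-\eps)^n\le n\eps .
\]
The integrand is nonnegative, and it exceeds $1/2$ where $\psi_t<\varphi_t-1/\lambda$.
\end{proof}

\begin{defi}
A point $p\in T(\Sk_\eps)$, with $x=x(p)$, is \emph{good} if:
\begin{enumerate}[(a)]
\item $\psi_t(p)\ge\varphi_t(p)-1/\lambda$;
\item $\tilde\varphi_t(p)\ge f_t(x)-\lambda^{-1/2}$;
\item there is an affine function $\ell$ with $\ell(x)=f_t(x)$ and $0\le f_t-\ell\le\tau\delta$ on $B(x,3\delta)$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{lem:good}
For $t$ small, the good points have measure at least $1-C\eps$.
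\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:measure}, \ref{lem:minorant} and~\ref{lem:convex}, it suffices to consider (c). Put $b\doteq3\sqrt n\,\delta\le\eps/2$, and
\[
J(x)\doteq\sum_{j=1}^n\big(f_t(x+be_j)-2f_t(x)+f_t(x-be_j)\big)\ge0 .
\]
Let $\ell$ be a supporting affine function of $f_t$ at $x$. The ball $B(x,3\delta)$ lies in the convex hull of the points $x\pm be_j$, and $f_t-\ell\le J(x)$ at these points. So (c) holds whenever $J(x)\le\tau\delta$.

For an $L$-Lipschitz function of one variable, the integral of the second difference with step $b$ over any interval is at most $2Lb^2$. Hence $\int_{\Sk_\eps}J\,\mathrm dx\le CL\delta^2$. The set $\{J>\tau\delta\}$ therefore has measure at most $CL\delta/\tau\le C\eps$.
\end{proof}

\subsection{The barrier}

\begin{prop}\label{prop:barrier}
Let $t$ be small, and let $x_0\in\sigma_P$ be the image of a good point. There is a continuous $\omega_t$-psh function $u\ge0$ on $X_t$ such that:
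\begin{enumerate}[(i)]
\item $u\ge c\delta/2$ at every point outside $T(B(x_0,\delta))$;
\item $u(p)\le2\kappa c\delta$ at every good point $p$ of $T(\overline B(x_0,\kappa\delta))$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the slope of the minorant.}
Let $h_t$ be the fibre maximum of the psh function $\tilde\psi_t\doteq\psi_t+(1-\eps)\rho_P/\lambda$. By Lemma~\ref{lem:minorant} and conditions (a) and (b),
\begin{equation}\label{eq:hf}
h_t\le f_t+o(1),\qquad h_t(x_0)\ge f_t(x_0)-o(1).
\end{equation}
Let $\ell$ be given by (c) at $x_0$; note that $|\nabla\ell|\le L$. For $t$ small, the convex function $h_t-\ell$ is at most $2\tau\delta$ on $B(x_0,3\delta)$, and at least $-\tau\delta$ at the centre. By convexity it is at least $-4\tau\delta$ on the whole ball. Consequently $h_t-\ell$ is $6\tau$-Lipschitz on $B(x_0,2\delta)$, and
\begin{equation}\label{eq:hlow}
h_t\ge f_t-5\tau\delta\qquad\text{on }B(x_0,3\delta).
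\end{equation}

\emph{Step 2: regularization.}
Apply Theorem~\ref{thm:reg} to $\psi_t$, with $a=1-\eps$. Since $6\Lambda\tau\le c$, Lemma~\ref{lem:wells}(ii) applies to $\tilde\psi_t$. So, uniformly on $T(\overline B(x_0,\delta))$,
\[
\psi_t^c=K_P\tilde\psi_t+O(1/\lambda)=h_t\circ x+o(1).
\]

\emph{Step 3: adding a cone.}
The functions $x_1,\dots,x_n$ are restrictions of components of $\Log_t$. By Lemma~\ref{lem:pl}(i), $c|x-x_0|$ extends from the tube to a $C_0c\theta_t$-psh function $G$ on $X_t$. Since $(C_0+C_1)c\le\eps$, the sum $\psi_t^c+G$ is $\theta_t$-psh. Thus
\[
w\doteq\psi_t^c+G-\varphi_t
\]
is continuous and $\omega_t$-psh on $X_t$. On $T(\overline B(x_0,\delta))$ we have
\begin{equation}\label{eq:w}
w=(h_t-f_t)+(f_t-\tilde\varphi_t)+c|x-x_0|+o(1).
\end{equation}
The second term is nonnegative, and $5\kappa<1/2$. So by \eqref{eq:hlow}, at every point with $|x-x_0|=\delta$ and for $t$ small,
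\[
w\ge c\delta-5\tau\delta-o(1)>c\delta/2 .
\]

\emph{Step 4: gluing.}
Define
\[
u\doteq\begin{cases}\max\{w,0\}&\text{on }T(B(x_0,\delta)),\\ \max\{w,c\delta/2\}&\text{elsewhere.}\end{cases}
\]
Both expressions equal $w$ near the boundary of the tube, and constants are $\omega_t$-psh. So $u$ is continuous and $\omega_t$-psh, and it satisfies (i). At a good point with $|x-x_0|\le\kappa\delta$, formulas \eqref{eq:w} and \eqref{eq:hf} together with (b) give $w\le\kappa c\delta+o(1)$. This proves (ii).
\end{proof}

\subsection{The metric estimate}

\begin{prop}\label{prop:ball}
Put $\nu\doteq\eps\delta^n$ and $s\doteq\nu c\delta/(16nH)$. For $t$ small, there is a set of good points of measure at least $1-C\eps$ such that $B(p,\sqrt s)\subseteq T(\Sk_{\eps/2})$ for each $p$ in this set.
\end{prop}

\begin{proof}
In each face, choose a maximal $\kappa\delta$-separated subset of the image of the good points. We obtain at most $C\delta^{-n}$ points $x_0$, and the tubes $T(\overline B(x_0,\kappa\delta))$ cover all the good points.

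For each $x_0$, apply Lemma~\ref{lem:harnack} to the barrier $u$ of Proposition~\ref{prop:barrier}, and discard the exceptional set. The total measure discarded is at most $C\delta^{-n}\nu=C\eps$. If $p$ is a remaining good point of $T(\overline B(x_0,\kappa\delta))$, then
\[
\sup_{B(p,\sqrt s)}u\le H\big(2\kappa c\delta+2ns/\nu\big)\le c\delta/4 .
\]
By Proposition~\ref{prop:barrier}(i), the ball $B(p,\sqrt s)$ lies in $T(B(x_0,\delta))$. We conclude with Lemma~\ref{lem:good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $p$ be as in Proposition~\ref{prop:ball}. The functions $x_j$ are pluriharmonic, hence harmonic, on $B(p,\sqrt s)$, and they are bounded by $1$.

We use the estimate of Cheng--Yau \cite{CY75}: when the Ricci curvature is nonnegative, a harmonic function bounded by $1$ on a ball of radius $r$ has gradient at most $C_n/r$ on the ball of radius $r/2$. It gives $\tr_{\omega_t}\ofl\le C/s$ on $B(p,\sqrt s/2)$. By Lemma~\ref{lem:measure}, the eigenvalues of $\omega_t$ with respect to $\ofl$ have bounded product. Hence
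\begin{equation}\label{eq:twosided}
C^{-1}s\,\ofl\le\omega_t\le Cs^{-(n-1)}\ofl\qquad\text{on }B(p,\sqrt s/2).
\end{equation}

Consider a straight segment in the coordinates $\xi$, starting at $p$, of Euclidean length less than $C^{-1}s^{n/2}$. As long as it stays in $B(p,\sqrt s/2)$, its $\omega_t$-length is less than $\sqrt s/2$, by \eqref{eq:twosided} and for $C$ large. So it never leaves this ball. The torus fibres have Euclidean diameter $O(1/\lambda)$. Therefore, for $t$ small, $B(p,\sqrt s/2)$ contains the tube over $B(x(p),\tfrac12C^{-1}s^{n/2})$.

Now $s$ is a fixed multiple of $\eps^{n^2+4n+5}$. For $\eps_0$ small, the radius of this last ball exceeds $\eps^N$, and \eqref{eq:twosided} implies $\eps^N\ofl\le\omega_t\le\eps^{-N}\ofl$. Let $R_{t,\eps}$ be the closure of the set of all such $x(p)$. By Lemma~\ref{lem:measure}, $\mu_0(R_{t,\eps})\ge1-C\eps$.
\end{proof}

\section{Special Lagrangian fibrations and the SYZ conjecture}\label{sec:syz}

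We use the interior form of Calabi's estimate. A Ricci-flat K\"ahler metric on a ball of $\C^n$ that is uniformly equivalent to the Euclidean metric is bounded in every $C^k$ norm on smaller balls, in terms of $n$, $k$, the radii and the equivalence constant. See \cite{SW12}, applied to a stationary flow.

We apply this on the universal covers of the tubes. By Theorem~\ref{thmB}, the coefficients of $\omega_t$ in the coordinates $\xi$ are bounded in every $C^k$ norm over the $\eps'$-neighbourhood of $R_{t,\eps}$, for each $\eps'<\eps^N$. The bounds do not depend on $t$ or $\omega$.

\subsection{The limit potential}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Put $\eps_k\doteq2^{-k}\eps_0$. By Lemma~\ref{lem:convex} and a diagonal argument, we may assume that $f_t$ converges locally uniformly on $\Sk$ to a function $f$, convex on each face. We may also assume that, for each $k$, the sets $R_{t,\eps_k}$ converge in the Hausdorff sense to a compact set $R_k$. Then $\mu_0(R_k)\ge1-C\eps_k$.

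Let $R$ be the union of the open $\eps_k^N$-neighbourhoods of the $R_k$. The $\eps_k^N$-neighbourhood of the complement of $R$ misses $R_k$, so it has measure at most $C\eps_k$. This proves (i).

Over a compact subset of $R$, the forms $\ddc\tilde\varphi_t$ are eventually bounded in every $C^k$ norm and uniformly positive. By Lemma~\ref{lem:convex}, $\tilde\varphi_t\to f\circ x$ in $L^1_{\mathrm{loc}}(R+i\R^n)$. Elliptic regularity improves this to $C^\infty_{\mathrm{loc}}$ convergence. The term $\rho_P/\lambda$ tends to zero in $C^\infty_{\mathrm{loc}}$, because the $z_j$ are exponentially small in $\lambda$. Passing to the limit in Lemma~\ref{lem:measure}, we get $\det D^2f=4^nc_P$. This proves (ii).

Finally, (iii) follows from the uniform convergence in (ii) and the last sentence of Section~\ref{sec:trop}.
\end{proof}

\subsection{Main theorem}

The last step is the perturbation argument of McLean \cite{McL98} and Zhang \cite{Zha17}, used in the same way in \cite{Li22}.

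\begin{theorem}[Theorem~\ref{thmA}]
For $0<\eps\le\eps_0$ and $t$ small, $T(R_{t,\eps})$ is contained in an open set $W_t$ fibred by special Lagrangian tori, with constant phase over each face. In particular $\mu_t(W_t)\ge1-C\eps$.
\end{theorem}

\begin{proof}
Work over one face $\sigma_P$, and let $U$ be the $\eps^N/2$-neighbourhood of $R_{t,\eps}$ in it. Use the coordinates $\lambda\xi=\eta+i\vartheta$, with $\vartheta\in\mathbb T\doteq(\R/2\pi\Z)^n$.

Fix $\eta_0\in\lambda U$. Let $M$ be the mean of the matrix $(\partial^2\tilde\varphi_t/\partial\xi_j\partial\bar\xi_k)$ over the torus $\{\eta=\eta_0\}$. Derivatives along the torus have mean zero, so $M$ is real and symmetric. Its eigenvalues lie in $[\eps^N,\eps^{-N}]$. Normalize $\Omega_t$ by a complex constant, depending on $t$ and $P$, so that its period on the tori $\{\eta=\text{const}\}$ is $(2\pi)^n$. The bounds above and the proof of Lemma~\ref{lem:measure} give, in every $C^k$ norm on $\{|\eta-\eta_0|\le2\}\times\mathbb T$,
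\begin{equation}\label{eq:flat}
\lambda^2\omega_t=2\sum M_{jk}\,\mathrm d\eta_j\wedge\mathrm d\vartheta_k+o(1),\qquad
\Omega_t=\bigwedge_j(\mathrm d\vartheta_j-i\,\mathrm d\eta_j)+o(1).
\end{equation}

Let $|b-\eta_0|\le1$, and let $g\in C^{2,1/2}(\mathbb T,\R^n)$ be small with mean zero. Let $\mathcal S(b,g)$ be the pull-back of the pair $(\lambda^2\omega_t,\operatorname{Im}\Omega_t)$ to $\mathbb T$ by the graph $\eta=b+g(\vartheta)$. Both forms are closed with zero periods: the first because $\omega_t$ has a potential on the tube, and the second by our normalization. So $\mathcal S$ takes values in the space of pairs consisting of an exact $2$-form and an exact $n$-form of class $C^{1,1/2}$.

For the flat forms in \eqref{eq:flat}, we have $\mathcal S(b,0)=0$, and the derivative in $g$ at $0$ is
\[
g\longmapsto\Big(2\,\mathrm d\big(\textstyle\sum M_{jk}g_j\,\mathrm d\vartheta_k\big),\ -(\operatorname{div}g)\,\mathrm d\vartheta_1\wedge\dots\wedge\mathrm d\vartheta_n\Big).
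\]
Up to constant factors, this is $\mathrm d\oplus\mathrm d^*$ on the flat torus $(\mathbb T,M)$, acting on $1$-forms orthogonal to the harmonic ones. By Hodge theory it is an isomorphism, and its inverse is bounded in terms of $\eps$.

By \eqref{eq:flat} and the implicit function theorem, for $t$ small the equation $\mathcal S(b,g)=0$ has a unique solution $g_b$ in a small ball independent of $t$. Moreover $\|g_b\|+\|\partial_bg_b\|=o(1)$. The solution is smooth by elliptic regularity, and by uniqueness it does not depend on $\eta_0$. The graph of $b+g_b$ is a special Lagrangian torus.

Consider the map
\[
\lambda U\times\mathbb T\to X_t,\qquad (b,\vartheta)\mapsto(b+g_b(\vartheta),\vartheta).
\]
It is $C^1$-close to the identity. Two points with the same image are at distance $o(1)$, and the map is injective on unit balls. So it is a diffeomorphism onto an open set. For $\eta\in\lambda R_{t,\eps}$ the equation $b+g_b(\vartheta)=\eta$ is solved by contraction in the unit ball about $\eta$, so this open set contains the tube over $R_{t,\eps}\cap\sigma_P$.

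Let $W_t$ be the union of these open sets over all essential points $P$. The bound on its measure follows from Theorem~\ref{thmB} and Lemma~\ref{lem:measure}. Replacing $\eps$ by a small multiple of it gives Theorem~\ref{thmA}.
\end{proof}

\end{document}
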